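\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}

\newcommand\la{\lambda}
\newcommand\si{\sigma}
\newcommand\be{\beta}
\newcommand\de{\delta}
\newcommand\om{\omega}
\newcommand\eps{\varepsilon}
\newcommand\vp{\varphi}
\newcommand\bR{{\mathbb R}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cL{{\mathcal L}}
\newcommand\cU{{\mathcal U}}
\newcommand\Wloc{W^{-1}_{2,\mathrm{loc}}}
\newcommand\Wunif{W^{-1}_{2,\mathrm{unif}}}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\Iso{Iso}

\begin{document}

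\title[The periodic Killip--Simon theorem]{The Killip--Simon theorem for Sturm--Liouville operators with singular potentials and periodic background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 34A55, Secondary 34B24, 34L40, 47B36}
\keywords{Inverse spectral problems, Sturm--Liouville operators, singular potentials, periodic potentials, sum rules}

\begin{abstract}
We prove a Killip--Simon theorem for Sturm--Liouville operators on the half-line over an arbitrary periodic background, which may be a distribution from $\Wloc$ and may have infinitely many open gaps. For potentials that are uniformly locally in $W_2^{-1}$, a Lieb--Thirring condition and an entropy condition on the spectral measure hold if and only if the trace of the transfer matrix over a moving period is $L_2$-close to the discriminant of the background. We solve the corresponding inverse problem. We also show that closeness to the isospectral torus, which is the correct condition for Jacobi matrices, is too strong for every periodic potential.
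\end{abstract}
\maketitle

\section{Introduction}\label{sec:intr}

Let $q$ be a real-valued distribution of the class $\Wloc$ on $\bR_+$, that is, $q=\si'$ with $\si\in L_2(0,L)$ for every $L>0$. Assume that the expression $-\frac{d^2}{dx^2}+q$ is bounded below. We write $T$ for the Dirichlet operator it generates in $L_2(\bR_+)$ and $d\rho=w\,d\la+d\rho_{\mathrm s}$ for the Lebesgue decomposition of its spectral measure; the definitions are recalled in Section~\ref{sec:pre}.

On a finite interval the spectral data of such operators are completely described. Hryniv and Mykytyuk did this for $W_2^{-1}(0,1)$ in~\cite{HMinv} and for the scale $W_2^{s-1}(0,1)$, $s\in[0,1]$, in~\cite{HMscale}; see also~\cite{SS}. On the half-line one asks which measures belong to potentials that approach a given background in a square summable way. Killip and Simon answered this for the zero background, first for Jacobi matrices~\cite{KS1} and then for potentials in $L_2(\bR_+)$~\cite{KS2}. For periodic Jacobi matrices the answer is due to Damanik, Killip, and Simon~\cite{DKS}.

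\begin{theoremA}
Let a periodic Jacobi matrix have spectrum $E$, with all gaps open, and let $\mathcal J$ be a bounded one-sided Jacobi matrix with spectral density $w$. The distances from the shifts of $\mathcal J$ to the isospectral torus are square summable if and only if $E$ is the essential spectrum of $\mathcal J$, the eigenvalues $\la_p\notin E$ obey $\sum\dist(\la_p,E)^{3/2}<\infty$, and $\int_E\dist(\la,\bR\setminus E)^{1/2}\log w\,d\la>-\infty$.
\end{theoremA}

Yuditskii~\cite{Yu} extended Theorem~A to all finite unions of intervals. For periodic Sturm--Liouville operators less is in the literature. The operator identity behind Theorem~A was carried over to them in~\cite{DKS}, and Killip~\cite{Ki} proved that $L_2$-perturbations preserve the absolutely continuous spectrum. We know of no necessary and sufficient condition there. The difficulty is that a typical periodic potential has infinitely many open gaps, and on the scale of $\sqrt\la$ their lengths tend to zero.

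The aim of this paper is to give such a condition for every periodic potential. Fix a real $1$-periodic $q_0\in\Wloc(\bR)$. Objects related to its restriction to $\bR_+$ carry the index $0$. Let $\Delta(\la)$ be the discriminant of $q_0$ and let $E=\Delta^{-1}([-2,2])$. Let $\vp_0(\cdot,\la)$ be the solution vanishing at $0$ with unit quasi-derivative there, and put
\[
 h(\la):=-\vp_0(1,\la)\dot\Delta(\la),\qquad \Phi(t):=t-1-\log t ,
\]
where the dot denotes $d/d\la$. On $E$ one has $h\ge0$ and $hw_0=\frac1{2\pi}|\dot\Delta|\sqrt{4-\Delta^2}$. The spectral conditions are the following:
\begin{itemize}
\item[(A1)] the set $\supp\rho\setminus E$ is at most countable, and its points $\la_p$ satisfy
\[
 \sum_p\bigl(\Delta(\la_p)^2-4\bigr)^{3/2}<\infty;
\]
\item[(A2)] $\displaystyle\int_E\Phi\Bigl(\frac w{w_0}\Bigr)\,h\,w_0\,d\la+\int_E h\,d\rho_{\mathrm s}<\infty$.
\end{itemize}

On the side of the potential we use the \emph{moving discriminant} $\Delta_x(\la)$, the trace of the transfer matrix of $-u''+qu=\la u$ across $[x,x+1]$; see~\eqref{eq:moving}. For $q=q_0$ it equals $\Delta(\la)$. We put $\|q\|_{-1,(a,b)}:=\min_c\|\si-c\|_{L_2(a,b)}$ and write $q\in\Wunif$ if $\sup_n\|q\|_{-1,(n,n+2)}<\infty$. This class plays the role of bounded Jacobi matrices. The main result is as follows.

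\begin{theorem}\label{thm:main}
For a real $q\in\Wunif$ the following statements are equivalent:
\begin{itemize}
\item[(i)] $\displaystyle\int_0^\infty\!\!\int_{\bR}\bigl|\Delta_x(k^2)-\Delta(k^2)\bigr|^2\,dk\,dx<\infty$;
\item[(ii)] $\Delta(T)-\Delta(T_0)$ is a Hilbert--Schmidt operator;
\item[(iii)] the spectral measure of $T$ satisfies \textup{(A1)} and \textup{(A2)}.
\end{itemize}
Statements \textup{(ii)} and \textup{(iii)} are equivalent for every semibounded $q\in\Wloc$.
\end{theorem}

Nothing is assumed about the gaps: any of them may be open or closed.

To solve the inverse problem one more condition is needed. It is the counterpart of the $\ell_2$-asymptotics of the norming constants in~\cite{HMinv,HMscale}. With $\Lambda_j:=[\pi^2(j-\frac12)^2,\pi^2(j+\frac12)^2)$, $j\ge1$, it reads
\begin{itemize}
\item[(A3)] the numbers $j^{-2}\bigl(\rho(\Lambda_j)-\rho_0(\Lambda_j)\bigr)$ form an $\ell_2$-sequence.
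\end{itemize}

\begin{theorem}\label{thm:inverse}
A locally finite positive Borel measure $\rho$ on $\bR$ is the spectral measure of a real semibounded $q\in\Wloc$ with $\Delta(T)-\Delta(T_0)$ Hilbert--Schmidt if and only if it satisfies \textup{(A1)}, \textup{(A2)}, and \textup{(A3)}. The potential is then unique.
\end{theorem}

For example, $\rho_0$ may be augmented by any finite singular measure on $E$.

The last theorem explains why (i) differs from the condition in Theorem~A. Let $\Iso$ be the set of real $1$-periodic potentials in $\Wloc(\bR)$ with discriminant $\Delta$, and put
\[
 d_n(q):=\inf_{p\in\Iso}\|q-p\|_{-1,(n,n+2)}.
\]

\begin{theorem}\label{thm:dist}
If $\sum d_n(q)^2<\infty$, then $q\in\Wunif$ and \textup{(i)--(iii)} hold. On the other hand, for every $q_0$ there is a $q\in\Wunif$ that satisfies \textup{(i)--(iii)} and has $\sum d_n(q)^2=\infty$.
\end{theorem}

Condition (A2) forces $w>0$ a.e.\ on $E$. Hence every perturbation $q-q_0\in W_2^{-1}(\bR_+)$ preserves the absolutely continuous spectrum, which extends the theorems of~\cite{DK,Ki} to distributions. Decaying distributional perturbations of the zero potential were studied in~\cite{LSW}. We work at the level $s=0$ of the Sobolev scale only, and we do not claim that (i) and (ii) are equivalent outside $\Wunif$.

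The idea of treating $\Delta(T)$ as a block Jacobi matrix comes from~\cite{DKS}. Writing the Szeg\H{o}-type term as a relative entropy follows~\cite{KS1,GNR}. In our case the blocks are operators in $L_2(0,1)$. A sum rule for Hilbert--Schmidt perturbations of the free matrix with operator blocks was recently proved in~\cite{Inf}. It does not apply to $\Delta(T)$, whose corner block is a compact perturbation of a reflection and is therefore not compact. This produces a term of the wrong sign, which we control by a cubic trace estimate (Lemma~\ref{lem:bound}).

Section~\ref{sec:pre} contains definitions and basic estimates. In Section~\ref{sec:kernel} we study the kernel of $\Delta(T)$, show that (i) is equivalent to (ii), and prove Theorem~\ref{thm:dist}. The equivalence of (ii) and (iii) is established in Section~\ref{sec:measure}, and Theorem~\ref{thm:inverse} in Section~\ref{sec:inverse}. The facts about block Jacobi matrices that we need are proved in Appendix~\ref{sec:block}.

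\section{Preliminaries}\label{sec:pre}

Put $u^{[1]}:=u'-\si u$ and $l(u):=-(u^{[1]})'-\si u'$. The equation $l(u)=\la u$ is the system
\begin{equation}\label{eq:sys}
 \frac d{dx}\binom u{u^{[1]}}=\begin{pmatrix}\si&1\\-\si^2-\la&-\si\end{pmatrix}\binom u{u^{[1]}} .
\end{equation}
We denote by $M(x,y)=M(x,y;\la)$ its transfer matrix from $y$ to $x$ and set $\vp(x,\la):=M_{12}(x,0;\la)$. With $\de(x):=\si(x+1)-\si(x)$, the moving discriminant is defined for a.e.\ $x$ by
\begin{equation}\label{eq:moving}
 \Delta_x:=\tr M(x+1,x)+\de(x)M_{12}(x+1,x).
\end{equation}
This is the trace of the transfer matrix for the pair $(u,u')$. Neither $\vp$ nor $\Delta_x$ changes when a constant is added to $\si$.

Consider $l$ on the compactly supported functions $u$ for which $u$ and $u^{[1]}$ are absolutely continuous, $l(u)\in L_2$, and $u(0)=0$. We call $q$ \emph{semibounded} if this operator is bounded below. Its closure $T$ is then selfadjoint~\cite{HMsa}. Every $q\in\Wunif$ is semibounded~\cite{HMper}. The spectral measure is the unique $\rho$ for which $\cU f:=\int f(x)\vp(x,\cdot)\,dx$ extends to a unitary map of $L_2(\bR_+)$ onto $L_2(\rho)$ that turns $T$ into multiplication by $\la$~\cite{EGNT}.

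Throughout, $\la=k^2$ and $\|\cdot\|_*$ is the norm of $L_2(\bR,dk)$. The space $PW_a$ consists of the entire functions of $k$ of type at most $a$ with finite norm $\|\cdot\|_*$. The Hilbert--Schmidt norm is $\|\cdot\|_2$. For a Hilbert--Schmidt Volterra operator $K$, with scalar or matrix kernel, we have $\det_2(I+K)=1$, and Carleman's inequality gives $\|(I+K)^{-1}\|\le\exp\frac12(1+\|K\|_2^2)$.

The following is a form of the transformation operator theorem of~\cite{HMtr}.

\begin{lemma}\label{lem:PW}
Let $\si\in L_2(0,L)$ be complex-valued, let $x\le L$, and put $M=M(x,0)$. The functions
\[
 M_{11}-\cos kx,\qquad M_{22}-\cos kx,\qquad kM_{12}-\sin kx,\qquad M_{12}
\]
belong to $PW_x$. As functions of $\si$ with values in $L_2(\bR,dk)$ they are holomorphic, and they are bounded and Lipschitz on balls, uniformly in $x$.
\end{lemma}

\begin{proof}
Bounds for $|k|\le1$ are clear. For $|k|\ge1$, conjugation by $\diag(1,k)$ turns the matrix in~\eqref{eq:sys} into
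\[
 k\mathsf J+\si\mathsf D-\frac{\si^2}k\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
 \mathsf J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad\mathsf D=\diag(1,-1).
\]
Gronwall's inequality gives the exponential type. It also shows that for real $k$ omitting the last term changes the solution by $O(1/|k|)$. Since $\mathsf D\mathsf J=-\mathsf J\mathsf D$, the solution of the remaining system is
\[
 e^{kx\mathsf J}+\sum_{n\ge1}\int_{0<t_1<\dots<t_n<x}\si(t_1)\cdots\si(t_n)\,e^{k(x-2t_n+\dots\pm2t_1)\mathsf J}\,\mathsf D^n\,dt .
\]
Apply Plancherel's theorem in $t_1$ and Minkowski's inequality in the other variables. The norm $\|\cdot\|_*$ of the $n$-th term is then at most $C\|\si\|_{L_2}\|\si\|_{L_1}^{n-1}/(n-1)!$. Thus the four maps are bounded on balls. They are holomorphic for each $k$, hence holomorphic as vector functions, hence Lipschitz on balls.
\end{proof}

By the Paley--Wiener theorem,
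\begin{equation}\label{eq:TO}
 M_{11}(\cdot,0)=(I+K_{\mathrm N})\cos kx,\qquad \vp=(I+K_{\mathrm D})\frac{\sin kx}k ,
\end{equation}
where $K_{\mathrm N}$ and $K_{\mathrm D}$ are Volterra operators whose kernels satisfy $\|K(x,\cdot)\|_{L_2(0,x)}\le C$. Here $C$ depends only on $L$ and $\|\si\|_{L_2(0,L)}$. We note two consequences.

First, if $\kappa$ is large in terms of $C$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:pos}
 M_{11}(x,0;-\kappa^2)\ge\tfrac12,\qquad M_{12}(1,0;-\kappa^2)\ge\tfrac12 .
\end{equation}
Second, put $\hat f(\la):=\int f(x)k^{-1}\sin kx\,dx$. Then $\hat f=\cU(I+K_{\mathrm D}^*)^{-1}f$, so $f\mapsto\hat f$ is bounded from $L_2(0,1)$ to $L_2(\rho)$. Taking $f=\sin\pi jx$, we see that every spectral measure satisfies
\begin{equation}\label{eq:mass}
 \rho(\Lambda_j)=O(j^2).
\end{equation}

We shall use the following facts of Floquet theory, which hold for singular potentials by~\cite{HMper,Ko,KT}.
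\begin{itemize}
\item[(F1)] The set $E$ is a union of bands with disjoint interiors, and $\Delta$ maps each interior diffeomorphically onto $(-2,2)$. All solutions obey $u(x+1)+u(x-1)=\Delta u(x)$. On $E$ the measure $\rho_0$ is absolutely continuous, with $w_0=\sqrt{4-\Delta^2}/(2\pi|\vp_0(1,\cdot)|)$.
\item[(F2)] The closure of the $j$-th gap, which may be a single point, contains a zero of $\dot\Delta$ and a zero of $\vp_0(1,\cdot)$. It lies in $\Lambda_j$ for large $j$. The gap lengths $\gamma_j$ obey $(\gamma_j/j)\in\ell_2$, and the maxima of $|\Delta|-2$ over these gaps are summable.
\item[(F3)] Let $b_0(x):=M_{12}(x+1,x)$ for the potential $q_0$. The derivative of $\Delta$ with respect to $q_0$ in a periodic direction $p$ is the pairing $\int_0^1p\,b_0\,dx$. In particular, $\dot\Delta=-\int_0^1b_0\,dx$.
\item[(F4)] The set $\Iso$ is compact in $W_2^{-1}(\bR/\mathbb Z)$.
\end{itemize}

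\begin{lemma}\label{lem:h}
There is an $\ell_2$-sequence $(\eps_j)$ such that $|\sin k|\le k|h|^{1/2}+\eps_j$ on $\Lambda_j$. On the $j$-th gap, $|h|\le C\gamma_j^2j^{-4}$. For every spectral measure $\rho$,
\begin{equation}\label{eq:offE}
 \int_{\bR\setminus E}\Bigl(|h|+(|\Delta|-2)\|\vp_0(\cdot,\la)\|^2_{L_2(0,1)}\Bigr)\,d\rho<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Write $k^2h$ as the product of $k\vp_0(1,\la)$ and $-\frac12\partial_k\Delta$. By Lemma~\ref{lem:PW}, each factor differs from $\sin k$ by a function in $PW_1$. The maxima of such a function over the sets $\Lambda_j$ are square summable, and the first claim follows. The same representation shows that $\dot\vp_0(1,\la)$ and $\ddot\Delta(\la)$ are $O(\la^{-1})$, so (F2) gives the second claim. Finally, $\|\vp_0\|^2_{L_2(0,1)}=O(\la^{-1})$ and $\supp\rho$ is bounded below, so~\eqref{eq:offE} follows from~\eqref{eq:mass} and (F2).
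\end{proof}

\section{The kernel of $\Delta(T)$}\label{sec:kernel}

Let $q$ be semibounded. The function $\Delta$ is bounded on the spectrum of $T$, so $J:=\Delta(T)$ is a bounded operator. We abbreviate $M^+:=M(x+1,x)$ and $M^-:=M(x,x-1)$.

\begin{lemma}\label{lem:N}
For each $x>0$ there is a unique $N(x,\cdot)\in L_2(\bR_+)$, vanishing outside $[x-1,x+1]$, such that for all $\la$
\begin{equation}\label{eq:N}
 \Delta\vp(x)-\vp(x+1)-\sgn(x-1)\vp(|x-1|)=\int N(x,y)\vp(y)\,dy .
\end{equation}
Its norm is locally bounded in $x$. For $x\ge1$,
\begin{equation}\label{eq:Nnorm}
 \|N(x,\cdot)\|\asymp\|\Delta-M^+_{11}-M^-_{22}\|_*+\|k(M^+_{12}-M^-_{12})\|_* ,
\end{equation}
with constants depending only on $\|\si\|_{L_2(x-1,x+1)}$.
\end{lemma}

\begin{proof}
Uniqueness follows from~\eqref{eq:TO}. Let $x<1$. By Lemma~\ref{lem:PW}, the left-hand side of~\eqref{eq:N} multiplied by $k$ is an odd function in $PW_{x+1}$ with bounded norm. Now~\eqref{eq:TO} gives $N(x,\cdot)$.

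Let $x\ge1$, and let $c$ and $s$ be the solutions with data $(1,0)$ and $(0,1)$ at $x$. For $g\in L_2(x-1,x+1)$ put $g_\pm(t):=g(x\pm t)$, $t\in(0,1)$. Apply~\eqref{eq:TO} on both sides of $x$. We find that $\int gc$ is the cosine transform of a function $g_1\in L_2(0,1)$ and that $k\int gs$ is the sine transform of a function $g_2\in L_2(0,1)$, where
\[
 \binom{g_1}{g_2}=\begin{pmatrix}1&1\\1&-1\end{pmatrix}(I+K)\binom{g_+}{g_-}
\]
and $K$ is a Volterra operator with controlled Hilbert--Schmidt norm. Hence $g\mapsto(\int gc,\,k\int gs)$ is an isomorphism onto the pairs formed by an even and an odd function from $PW_1$. Choose $g=N(x,\cdot)$ so that
\begin{align*}
 \textstyle\int gc&=\Delta-c(x+1)-c(x-1)=\Delta-M^+_{11}-M^-_{22},\\
 \textstyle\int gs&=-s(x+1)-s(x-1)=M^-_{12}-M^+_{12}.
\end{align*}
Since $\vp=\vp(x)c+\vp^{[1]}(x)s$, both~\eqref{eq:N} and~\eqref{eq:Nnorm} follow.
\end{proof}

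Let $S$ be the right shift by $1$ in $L_2(\bR_+)$. Let $(Rf)(x):=f(1-x)$ for $x<1$ and $(Rf)(x):=0$ otherwise. Integrating~\eqref{eq:N} against a compactly supported function, we get
\begin{equation}\label{eq:J}
 J=S+S^*-R+N ,
\end{equation}
where $N$ is the integral operator with kernel $N(x,y)$. The kernel is symmetric because $J$ is. By (F1), $N_0(x,\cdot)=0$ for $x\ge1$, so $N_0$ is a Hilbert--Schmidt kernel supported in $[0,1]^2$. Thus (ii) means that $\int\|N(x,\cdot)\|^2dx<\infty$.

Now let $q\in\Wunif$. On each interval of fixed length that occurs below we subtract a constant from $\si$, so that its $L_2$-norm there is bounded independently of the position of the interval. Let $\de_n$ be the mean of $\de$ over $(n-1,n+1)$; these numbers are bounded. Put
\[
 e_n:=\|\de-\de_n\|_{L_2(n-1,n+1)}=\|q(\cdot+1)-q\|_{-1,(n-1,n+1)} .
\]
Up to absolute constants, $e_n$ is the norm of $\de'$ as a functional on the functions from $W_2^1(n-1,n+1)$ that vanish at the endpoints.

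\begin{lemma}\label{lem:delta}
For $n\ge3$,
\[
 e_n^2\le C\int_{n-1}^{n+1}\|\Delta_x-\Delta\|_*^2\,dx,\qquad e_n^2\le C\int_{n-2}^{n+3}\|N(x,\cdot)\|^2\,dx .
\]
\end{lemma}

\begin{proof}
Fix $\la=-\kappa^2$ with $\kappa$ large, and let $\chi\in C_0^\infty(n-1,n+1)$.

Put $b(x):=M^+_{12}$. By~\eqref{eq:sys},
\begin{equation}\label{eq:b}
 b'=M^+_{22}-M^+_{11}+\bigl(\si(x+1)+\si(x)\bigr)b,\qquad (\tr M^+)'=-\de\,b' .
\end{equation}
Therefore $\langle\de',b\chi\rangle=-\int(\Delta_x-\Delta)\chi'\,dx$. By~\eqref{eq:pos} and~\eqref{eq:b}, both $b$ and $1/b$ are bounded in $W_2^1(n-1,n+1)$. Also, $|\Delta_x(-\kappa^2)-\Delta(-\kappa^2)|\le C\|\Delta_x-\Delta\|_*$, because the difference lies in $PW_1$. This proves the first inequality.

For the second, let $\mathcal I:=(n-2,n+3)$ and $a(x):=M_{11}(x,n-2;-\kappa^2)$. Again $a$ and $1/a$ are bounded in $W_2^1(\mathcal I)$. If $f=a\tilde f$ with $\tilde f\in C_0^\infty(\mathcal I)$, then $f$ is in the domain of $T$ and $(T+\kappa^2)f=-a\tilde f''-2a'\tilde f'$. For two such functions $f$ and $g$, insert~\eqref{eq:J} into $\langle JTf,g\rangle=\langle Jf,Tg\rangle$ and integrate the shift terms by parts. With $X(x,y)=f(x)g(y)$ this gives
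\begin{equation}\label{eq:comm}
 \iint N(x,y)\,(l_x-l_y)X\,dx\,dy=\bigl\langle\de',\,X(\cdot,\cdot+1)-X(\cdot+1,\cdot)\bigr\rangle .
\end{equation}
By linearity and continuity, \eqref{eq:comm} holds for $X=a(x)a(y)Y(x,y)$ with any $Y\in C_0^\infty(\mathcal I^2)$. Here
\[
 (l_x-l_y)X=-a(x)a(y)(Y_{xx}-Y_{yy})-2a'(x)a(y)Y_x+2a(x)a'(y)Y_y .
\]
Take $Y=\chi(\frac{x+y-1}2)\vartheta(y-x)$, where $\vartheta\in C_0^\infty(\frac12,\frac32)$ is fixed and $\vartheta(1)=1$. Then $Y_{xx}-Y_{yy}=-2\chi'\vartheta'$. Moreover,
\[
 \iint a'(x)^2\chi'\bigl(\tfrac{x+y-1}2\bigr)^2dx\,dy\le2\|a'\|^2\|\chi'\|^2,
\]
and the same holds with $a'(y)$. Hence $\|(l_x-l_y)X\|_{L_2(\mathcal I^2)}\le C\|\chi\|_{W_2^1}$. The right-hand side of~\eqref{eq:comm} equals $\langle\de',a\,a(\cdot+1)\chi\rangle$, and the second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, equivalence of \textup{(i)} and \textup{(ii)}]
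Both conditions are insensitive to a bounded range of $x$. By Lemma~\ref{lem:delta}, each of them implies $\sum e_n^2<\infty$.

Let $x\in(n,n+1)$. The matrix $M^-$ is the transfer matrix across $[x,x+1]$ for $\si(\cdot-1)$. On that interval $\si(\cdot-1)$ is within $e_n$ of $\si-\de_n$ in $L_2$. The second column of the transfer matrix for $\si-\de_n$ consists of $M^+_{12}$ and $M^+_{22}+\de_nM^+_{12}$. By Lemma~\ref{lem:PW},
\[
 \|k(M^+_{12}-M^-_{12})\|_*+\|M^+_{22}+\de_nM^+_{12}-M^-_{22}\|_*\le Ce_n .
\]
Together with~\eqref{eq:moving} this gives
\[
 \|\Delta_x-M^+_{11}-M^-_{22}\|_*\le C\bigl(e_n+|\de(x)-\de_n|\bigr).
\]
In view of~\eqref{eq:Nnorm}, each of the quantities $\int_n^{n+1}\|N(x,\cdot)\|^2dx$ and $\int_n^{n+1}\|\Delta_x-\Delta\|_*^2dx$ is at most $C$ times the other plus $Ce_n^2$. Summation over $n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
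By Theorem~\ref{thm:main}, whose proof is completed in the next section, it is enough to consider (i).

Suppose that the numbers $d_n(q)$ are bounded. By (F4), $q\in\Wunif$. Compare~\eqref{eq:moving} with the same formula for the element of $\Iso$ nearest to $q$ on $(n,n+2)$. Lemma~\ref{lem:PW} gives
\begin{equation}\label{eq:dn}
 \int_n^{n+1}\|\Delta_x-\Delta\|_*^2\,dx\le Cd_n(q)^2 ,
\end{equation}
and the first claim follows.

For the second, put $\varsigma_m(x):=\sin2\pi mx$. By Lemma~\ref{lem:PW} and (F3), the discriminant of $q_0+\eps\varsigma_m'$ equals $\Delta+\eps D_m+O(\eps^2)$ in the norm $\|\cdot\|_*$, uniformly in $m$ and $|\eps|\le1$. Here $D_m=-\int_0^1\varsigma_mb_0'\,dx$. By~\eqref{eq:b} and Lemma~\ref{lem:PW}, $b_0'$ is square integrable in $(x,k)\in(0,1)\times\bR$. Hence $\|D_m\|_*\to0$. By (F4), also
\[
 \eta_m:=\sup_{p=\si_p'\in\Iso}\Bigl|\int_0^1(\si_0-\si_p)\varsigma_m\,dx\Bigr|\to0 .
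\]
Choose $m_j$ with $\|D_{m_j}\|_*\le2^{-j}$ and $\eta_{m_j}\le2^{-j-2}$. Divide $\bR_+$ into consecutive intervals of lengths $4^j$, $j\ge1$, and put $\si:=\si_0+2^{-j}\varsigma_{m_j}$ on the $j$-th of them.

If $[x,x+1]$ lies in the $j$-th interval, then $\|\Delta_x-\Delta\|_*\le C4^{-j}$. By~\eqref{eq:dn}, the $j$-th junction contributes $O(4^{-j})$ to the integral in (i). Thus (i) holds. If $(n,n+2)$ lies in the $j$-th interval, then testing against $\varsigma_{m_j}$ on $(n,n+1)$ gives $d_n(q)\ge2^{-j-2}$. There are $4^j-1$ such $n$, so $\sum d_n(q)^2=\infty$.
\end{proof}

\section{The spectral measure of $\Delta(T)$}\label{sec:measure}

Here $q$ is any semibounded potential, and we use the notation of Appendix~\ref{sec:block}. Put $\cH:=L_2(0,1)$ and identify $L_2(\bR_+)$ with $\bigoplus_{n\ge0}\cH$ by cutting the half-line at the integers.

By~\eqref{eq:J} and Lemma~\ref{lem:N}, $J$ is a block Jacobi matrix. The operators $B_0+R$ and $B_n$, $n\ge1$, are Hilbert--Schmidt, and $A_n=I+K_n$ with $K_n$ a Hilbert--Schmidt Volterra operator. For any Hilbert--Schmidt $K$ with $I+K$ invertible,
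\[
 \tr\Phi\bigl((I+K)^*(I+K)\bigr)=\|K\|_2^2-2\log|{\det}_2(I+K)|.
\]
This is immediate for $K$ of finite rank and extends by continuity. Hence $\tr\Phi(A_n^*A_n)=\|K_n\|_2^2$, and
\begin{equation}\label{eq:iiC}
 \text{(ii) holds if and only if }\ \cC<\infty .
\end{equation}
For the background we have $J_0=J_\be$ with $\be:=-R+N_0$. In particular, $\be^2-I$ is Hilbert--Schmidt. Recall that $W(y)=I-y\be+\be^2$. We write $\vp_0(\la)$ for the restriction of $\vp_0(\cdot,\la)$ to $(0,1)$.

\begin{lemma}\label{lem:beta}
The operator $\be$ has an orthonormal basis of eigenvectors, and for real $\la$
\[
 \langle W(\Delta(\la))\vp_0(\la),\vp_0(\la)\rangle=h(\la).
\]
\end{lemma}

\begin{proof}
Regard $\vp_0$ as a solution on the whole line. By~\eqref{eq:N} and (F1),
\[
 \be\vp_0=\Delta\vp_0-\vp_0(\cdot+1)=\vp_0(\cdot-1)\quad\text{on }(0,1).
\]
If $\vp_0(1,\la)=0$, then $\vp_0(\cdot-1)$ is a multiple of $\vp_0$. So the Dirichlet eigenfunctions of $q_0$ on $(0,1)$ are eigenvectors of $\be$.

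For arbitrary real $\la$ the same formula gives
\[
 \langle W(\Delta)\vp_0,\vp_0\rangle=\int_0^1\bigl[\vp_0(x)^2-\vp_0(x+1)\vp_0(x-1)\bigr]\,dx .
\]
The integrand is $b_0(x)$ times the Wronskian of the solutions $\vp_0$ and $\vp_0(\cdot-1)$. This Wronskian equals $-\vp_0(-1)=\vp_0(1)$. It remains to use (F3).
\end{proof}

Let $\Pi_m$ be the projection onto the first $m$ vectors of this basis. By~\eqref{eq:TO}, $\vp_0=V\vp$ on $(0,1)$, where $V-I$ is a Hilbert--Schmidt Volterra operator. The measure $\mu$ attached to $J$ and $V$ by~\eqref{eq:mu} is therefore given by
\begin{equation}\label{eq:push}
 \langle\mu(\Omega)f,f\rangle=\int_{\Delta^{-1}(\Omega)}|\langle f,\vp_0(\la)\rangle|^2\,d\rho(\la).
\end{equation}
For $q=q_0$ it is $\mu_\be$. Let $\mu_m:=\Pi_m\mu\Pi_m$, regarded as a measure in $\Pi_m\cH$, and let $t_m$ be the matrix function attached to it in~\eqref{eq:E}.

For $y\in(-2,2)$ let $\la_i(y)$ be the solution of $\Delta(\la)=y$ in the $i$-th band, and put $\tau_i(y):=(w/w_0)(\la_i(y))$. A change of variables gives
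\begin{equation}\label{eq:change}
 \int\sum_i\Phi(\tau_i)\,d\nu=\int_E\Phi(w/w_0)\,h\,w_0\,d\la .
\end{equation}

\begin{lemma}\label{lem:entropy}
For a.e.\ $y\in(-2,2)$ and all $m$,
\[
 \tr\Phi(t_m)\le\sum_i\Phi(\tau_i)\le\liminf_{m'\to\infty}\tr\Phi(t_{m'}).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:beta}, the vectors $u_i:=h(\la_i)^{-1/2}W(y)^{1/2}\vp_0(\la_i)$ have norm one. From~\eqref{eq:push} and the formula for $w_0$ we get
\[
 t_m=\sum_i\tau_i\,\langle\,\cdot\,,\Pi_mu_i\rangle\Pi_mu_i .
\]
For $q=q_0$ we have $\tau_i=1$ and $t_m=I$ for all $m$. So $(u_i)$ is a Parseval frame of unit vectors, that is, an orthonormal basis of $\cH$.

If $v$ is a unit eigenvector of $t_m$, its eigenvalue is the convex combination $\sum_i\tau_i|\langle v,u_i\rangle|^2$. Jensen's inequality, summed over an eigenbasis, gives the first estimate.

Suppose that $\tr\Phi(t_m)$ is bounded along a subsequence. Then so is $\|t_m\|$, and hence $(\tau_i)$ is bounded. Let $\tilde t_m$ be $t_m$ extended by the identity to the orthogonal complement of $\Pi_m\cH$. Then $\langle\tilde t_mu_i,u_i\rangle\to\tau_i$ for each $i$. By Jensen's inequality, $\tr\Phi(t_m)\ge\sum_i\Phi(\langle\tilde t_mu_i,u_i\rangle)$, and Fatou's lemma gives the second estimate.
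\end{proof}

Put $h_m(\la):=\langle W(\Delta(\la))\Pi_m\vp_0(\la),\Pi_m\vp_0(\la)\rangle$. By Lemma~\ref{lem:beta} and~\eqref{eq:W},
\begin{equation}\label{eq:hm}
 0\le h_m\nearrow h\ \text{ on }E,\qquad h_m\le h+\|\be\|(|\Delta|-2)\|\vp_0\|^2\ \text{ off }E .
\end{equation}
Formula~\eqref{eq:push} also shows that
\begin{equation}\label{eq:sing}
 \int\tr(W\,d\mu_m^\perp)=\int_Eh_m\,d\rho_{\mathrm s}+\int_{\bR\setminus E}h_m\,d\rho .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}, equivalence of \textup{(ii)} and \textup{(iii)}]\

\textbf{(iii) implies (ii).} The Hankel matrices of $\mu_m$ are compressions of those of $\mu$, so they are positive definite. The rank of $\mu_m(\{y\})$, $|y|>2$, does not exceed the number of $p$ with $\Delta(\la_p)=y$. By (A1), Lemma~\ref{lem:rel} applies to $\mu_m$, and
\[
 \cL(\mu_m)\le\sum_pF(\Delta(\la_p))<\infty .
\]
By (A2), Lemma~\ref{lem:entropy}, \eqref{eq:change}--\eqref{eq:sing}, and~\eqref{eq:offE}, the numbers $\cE(\mu_m)$ are bounded above.

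Let $G$ and $X$ be the operators of Lemma~\ref{lem:rel} for $\mu$, that is, $G=VV^*$ and $X=VB_0V^*-G\be$. Then $G$ is uniformly positive, and $G-I$ and $X$ are Hilbert--Schmidt. Since $\Pi_m$ commutes with $\be$, the corresponding matrices for $\mu_m$ are $\Pi_mG\Pi_m$ and $\Pi_mX\Pi_m$. Hence the numbers $\cB(\mu_m)$ are bounded, and~\eqref{eq:rel} gives $\sup_m\cC(\mu_m)<\infty$.

Extend $\mu_m$ to $\cH$ by taking its direct sum with the part of $\mu_\be$ in $(I-\Pi_m)\cH$. This does not change $\cC(\mu_m)$. Each moment of $\mu-\mu_\be$ is compact, because $V-I$ and all blocks of $J-J_0$ are. So the moments of the extended measures converge in norm to those of $\mu$. By Lemma~\ref{lem:C}, $\cC(\mu)<\infty$, and (ii) follows from~\eqref{eq:iiC}.

\textbf{(ii) implies (iii).} This time we compress the operator instead of the measure. Let $J^\ell$ be the block Jacobi matrix over $\Pi_\ell\cH$ with blocks $\Pi_\ell B_n\Pi_\ell$ and $\Pi_\ell A_n\Pi_\ell$. Let $\mu^\ell$ be the measure attached to $J^\ell$ and $V_\ell:=\Pi_\ell V\Pi_\ell$.

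Extend $J^\ell$ by $J_0$, and $V_\ell$ by $I$, to the orthogonal complements. By (ii), these extensions converge to $J$ and $V$ in the Hilbert--Schmidt norm. Since $\sup_n\|A_n^{-1}\|<\infty$, the hypotheses of Lemma~\ref{lem:bound} hold for all large $\ell$ with the same constant. Therefore
\begin{equation}\label{eq:unif}
 \cE^+(\mu^\ell)+\cL(\mu^\ell)\le C .
\end{equation}

The min--max values of $J^\ell$ above $2$ and below $-2$ converge to those of $J$. By~\eqref{eq:unif}, the spectrum of $J$ outside $[-2,2]$ is discrete, and the sum of $F$ over it, with multiplicities, is finite. As $J$ is multiplication by $\Delta$ in $L_2(\rho)$, this is (A1).

Fix $m$. The measures $\Pi_m\mu^\ell\Pi_m$ have uniformly bounded supports and converge weakly to $\mu_m$ as $\ell\to\infty$. By Lemma~\ref{lem:lsc} and~\eqref{eq:unif}, $\cE^+(\mu_m)\le C$. In particular,
\[
 \int\tr\Phi(t_m)\,d\nu+\int_Eh_m\,d\rho_{\mathrm s}\le C .
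\]
Let $m\to\infty$. Lemma~\ref{lem:entropy}, Fatou's lemma, \eqref{eq:change}, and~\eqref{eq:hm} give (A2). The theorem is proved.
\end{proof}

\section{The inverse problem}\label{sec:inverse}

Let $\rho$ be a locally finite measure that satisfies~\eqref{eq:mass} and has support bounded below. Let $\rho_*$ be the measure $\pi^{-1}\sqrt\la\,d\la$ on $\bR_+$, which corresponds to $q=0$. Define the even distribution
\[
 \om_\rho(x):=\int\frac{\cos kx-\mathbf 1_{\{\la<\pi^2/4\}}}{2\la}\,d(\rho-\rho_*)(\la),
\]
and let $Q$ have the kernel $Q(x,y):=\om_\rho(x-y)-\om_\rho(x+y)$. For $f\in C_0^\infty(0,\infty)$,
\begin{equation}\label{eq:Q}
 \int|\hat f|^2\,d\rho=\langle(I+Q)f,f\rangle .
\end{equation}
The next lemma is the half-line form of the reconstruction procedure of~\cite{HMinv}.

\begin{lemma}\label{lem:GL}
If $\rho$ is the spectral measure of a semibounded $q$, then $\om_\rho\in L_{2,\mathrm{loc}}(\bR)$, and $\rho$ determines $q$. Conversely, if $\om_\rho\in L_{2,\mathrm{loc}}(\bR)$ and $\supp\rho$ has a finite accumulation point, then $\rho$ is the spectral measure of a semibounded $q\in\Wloc$.
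\end{lemma}

\begin{proof}
Let $\rho$ be a spectral measure. By~\eqref{eq:TO} and~\eqref{eq:Q},
\[
 I+Q=(I+K_{\mathrm D})^{-1}(I+K_{\mathrm D}^*)^{-1}\quad\text{in each }L_2(0,L).
\]
So the kernel $Q$ is locally square integrable. Averaging it in the variable $x+y$ against a test function, we get $\om_\rho\in L_{2,\mathrm{loc}}$. A factorization with a Volterra factor is unique, so $\rho$ determines $K_{\mathrm D}$, hence $\vp$, hence $q$.

Conversely, fix $L$. The operator $Q$ is compact in $L_2(0,L)$, and~\eqref{eq:Q} extends to that space by continuity. The left-hand side of~\eqref{eq:Q} vanishes only for $f=0$, since $\hat f$ is entire. So $I+Q$ is uniformly positive, and the Gelfand--Levitan equation
\[
 Q(x,y)+K(x,y)+\int_0^xK(x,t)Q(t,y)\,dt=0,\qquad 0<y<x,
\]
has a unique solution $K(x,\cdot)\in L_2(0,x)$. Put
\[
 \si(x):=2\om_\rho(2x)-2\int_0^xK(x,t)Q(t,x)\,dt .
\]

Approximate $\om_\rho$ in $L_2(-2L,2L)$ by smooth even functions. The corresponding $K(x,\cdot)$ converge in $L_2$ uniformly in $x$, and the corresponding $\si$ converge in $L_2(0,L)$. For smooth data the classical theory~\cite{Le} gives
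\[
 \vp=(I+K)\frac{\sin kx}k,\qquad (I+K)(I+Q)(I+K^*)=I .
\]
By Lemma~\ref{lem:PW}, both identities pass to the limit. The function $\si$ does not depend on $L$. So for $q:=\si'$ the map $\cU$ is an isometry of $L_2(\bR_+)$ into $L_2(\rho)$.

For large $\kappa$, the functions $\int_0^Le^{-\kappa x}k^{-1}\sin kx\,dx$ lie in the range of $\cU$ and converge in $L_2(\rho)$ to $(\la+\kappa^2)^{-1}$ as $L\to\infty$. These limits span a dense subspace, so $\cU$ is unitary. Finally, $\cU l(u)=\la\,\cU u$ for compactly supported $u$ in the Dirichlet domain. Hence $q$ is semibounded and $\rho$ is its spectral measure.
\end{proof}

\begin{lemma}\label{lem:A3}
Let $\rho$ satisfy \textup{(A1)}, \textup{(A2)}, and~\eqref{eq:mass}. Then $\om_\rho\in L_{2,\mathrm{loc}}(\bR)$ if and only if \textup{(A3)} holds.
\end{lemma}

\begin{proof}
Condition (A1) implies that $\supp\rho$ is bounded below. Let $s_j$ be the contribution of $\Lambda_j$ to the integrals in (A2). Since $(\sqrt t-1)^2\le\Phi(t)$, the Cauchy--Schwarz inequality and~\eqref{eq:mass} give
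\[
 \int_{\Lambda_j\cap E}h^{1/2}\,d|\rho-\rho_0|\le Cj\,s_j^{1/2}.
\]
By Lemma~\ref{lem:h}, for large $j$ the integral of $|h|^{1/2}$ over $\Lambda_j\setminus E$ is $O(\gamma_j)$. Using that lemma once more, we conclude that
\[
 r_j:=\int_{\Lambda_j}|k-\pi j|\,\frac{d|\rho-\rho_0|}{k^2}\le C\bigl(s_j^{1/2}+\gamma_j/j+\eps_j\bigr)
\]
for large $j$. Thus $(r_j)\in\ell_2$.

Put $\theta_{j,p}:=\int_{\Lambda_j}(k-\pi j)^pk^{-2}\,d(\rho-\rho_0)$. Then $|\theta_{j,p}|\le(\pi/2)^{p-1}r_j$ for $p\ge1$. Up to a smooth function,
\[
 2(\om_\rho-\om_{\rho_0})(x)=\operatorname{Re}\sum_{p\ge0}\frac{(ix)^p}{p!}\sum_{j\ge1}\theta_{j,p}\,e^{i\pi jx}.
\]
The terms with $p\ge1$ converge in $L_{2,\mathrm{loc}}$, and $\om_{\rho_0}\in L_{2,\mathrm{loc}}$ by Lemma~\ref{lem:GL}. Therefore $\om_\rho\in L_{2,\mathrm{loc}}$ if and only if $(\theta_{j,0})\in\ell_2$. This is (A3), because $\theta_{j,0}=(\pi j)^{-2}(\rho-\rho_0)(\Lambda_j)+O(j^{-1})$.
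\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
The necessity of (A1) and (A2) is part of Theorem~\ref{thm:main}. That of (A3) then follows from Lemmas~\ref{lem:GL} and~\ref{lem:A3}.

Conversely, (A3) implies~\eqref{eq:mass}, and (A2) implies $E\subset\supp\rho$. By the same two lemmas, $\rho$ is the spectral measure of a unique semibounded $q$. By Theorem~\ref{thm:main}, $\Delta(T)-\Delta(T_0)$ is Hilbert--Schmidt.
\end{proof}

\appendix
\section{Block Jacobi matrices}\label{sec:block}

Let $\cH$ be a separable Hilbert space. A \emph{block Jacobi matrix} is a bounded selfadjoint block tridiagonal operator $J$ in $\bigoplus_{n\ge0}\cH$ with diagonal blocks $B_n$, such that the blocks $A_n$ mapping the $n$-th summand to the next one are boundedly invertible. Let $P$ be the restriction to the summand with index $0$, and let $\mathsf E_J$ be the resolution of the identity of $J$. Given a boundedly invertible $V$ in $\cH$, we put
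\begin{equation}\label{eq:mu}
 \mu:=VP\,\mathsf E_J\,P^*V^*,\qquad \cC:=\tfrac12\sum_{n\ge1}\tr B_n^2+\sum_{n\ge0}\tr\Phi(A_n^*A_n).
\end{equation}

\begin{lemma}\label{lem:C}
The block Hankel matrices of the moments of $\mu$ are uniformly positive, and $\cC=\cC(\mu)$ depends only on $\mu$. If the moments of measures $\mu_m$ of the same kind converge in norm to those of $\mu$, then $\cC(\mu)\le\liminf\cC(\mu_m)$.
\end{lemma}

\begin{proof}
The map $(c_0,\dots,c_n)\mapsto\sum_pJ^pP^*V^*c_p$ is block triangular, with invertible diagonal entries $C_p:=A_{p-1}\cdots A_0V^*$. Its Gram operator is the Hankel matrix, which is therefore uniformly positive.

Let $\mathsf P_n$ be the monic orthogonal operator polynomials of $\mu$. Then
\[
 \Gamma_n:=\int\mathsf P_n^*\,d\mu\,\mathsf P_n=C_n^*C_n,\qquad \Gamma_n':=\int y\,\mathsf P_n^*\,d\mu\,\mathsf P_n=C_n^*B_nC_n .
\]
Hence $\Gamma_n^{-1/2}\Gamma_n'\Gamma_n^{-1/2}$ and $\Gamma_n^{-1/2}\Gamma_{n+1}\Gamma_n^{-1/2}$ are unitarily equivalent to $B_n$ and $A_n^*A_n$. They are obtained from finitely many moments by algebraic operations, inversion, and square roots, so they depend on the moments continuously in norm. The trace of a nonnegative operator is lower semicontinuous, and the claim follows.
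\end{proof}

For a bounded selfadjoint $\be$ in $\cH$, let $J_\be$ have $B_0=\be$, all other $B_n$ equal to $0$, and all $A_n$ equal to $I$. Let $\mu_\be$ be its measure with $V=I$. The operator $W(y):=I-y\be+\be^2$ satisfies
\begin{equation}\label{eq:W}
 W(y)\ge1-y^2/4,\qquad W(y)\ge-\|\be\|(|y|-2)\quad\text{for }|y|\ge2 .
\end{equation}
Let $d\nu:=\frac1{2\pi}\sqrt{4-y^2}\,dy$ on $[-2,2]$. If $\be$ is diagonal with entries $\be_j$, then $J_\be$ is a direct sum of scalar Jacobi matrices. In that case $\mu_\be$ consists of $W^{-1}\nu$ and, for each $|\be_j|>1$, an atom of mass $1-\be_j^{-2}$ in the $j$-th diagonal entry. This atom sits at $\be_j+\be_j^{-1}$, where the $j$-th entry of $W$ vanishes.

From now on $\dim\cH<\infty$. Every compactly supported matrix measure with positive definite Hankel matrices then has the form~\eqref{eq:mu}. Write $\mu=f\nu+\mu^\perp$ with $\mu^\perp$ singular with respect to $\nu$. When the essential spectrum of $J$ lies in $[-2,2]$, put
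\[
 \cL(\mu):=\sum_pF(y_p),\qquad F(y):=\int_2^{|y|}\sqrt{t^2-4}\,dt,
\]
where $y_p$ are the eigenvalues outside $[-2,2]$, counted with multiplicity. On bounded subsets of $\{|y|\ge2\}$ we have $F(y)\asymp(|y|-2)^{3/2}$. We quote the matrix sum rule of~\cite{DKS}; see also~\cite[Ch.~4]{Si}.

\begin{proposition}\label{pro:P2}
If $V=I$ and the essential spectrum of $J$ lies in $[-2,2]$, then
\[
 -\int\log\det f\,d\nu+\cL(\mu)=\tfrac12\tr B_0^2+\cC(\mu),
\]
where both sides may be infinite. The first term on the left is nonnegative. As a function of the measure, it is lower semicontinuous under weak convergence.
\end{proposition}

Put
\begin{equation}\label{eq:E}
 t:=W^{1/2}fW^{1/2},\qquad \cE(\mu):=\int\tr\Phi(t)\,d\nu+\int\tr(W\,d\mu^\perp).
\end{equation}
Let $\cE^+(\mu)$ be the same expression with $W$ replaced by its positive part $W^+$ in the last integral. The two differ only through the mass of $\mu$ outside $[-2,2]$.

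\begin{lemma}\label{lem:rel}
Let the essential spectrum of $J$ lie in $[-2,2]$. Put $G:=\mu(\bR)$ and $X:=\int y\,d\mu-G\be$. Then
\begin{equation}\label{eq:rel}
 \cE(\mu)+\cL(\mu)=\cL(\mu_\be)+\cB(\mu)+\cC(\mu),
\end{equation}
where $\cB(\mu):=\tr\Phi(G)+\tr\bigl[\be(G^{-1}-I)X\bigr]+\frac12\tr\bigl[(G^{-1}X)^2\bigr]$.
\end{lemma}

\begin{proof}
We have $\int\tr(W\,d\mu)=\tr G-\tr\be X$. Apply Proposition~\ref{pro:P2} to $G^{-1/2}\mu G^{-1/2}$, whose block $B_0$ is similar to $\be+G^{-1}X$. This gives
\[
 \cE(\mu)+\cL(\mu)=\tr\Phi(G)-\tr\be X+\tfrac12\tr(\be+G^{-1}X)^2+\cC(\mu)-\int\log\det W\,d\nu .
\]
Subtract the same identity for $\mu_\be$, for which $G=I$, $X=0$, and $\cE=\cC=0$.
\end{proof}

\begin{lemma}\label{lem:lsc}
The functional $\cE^+$ does not increase when $\mu$ and $\be$ are compressed to an invariant subspace of $\be$. It is lower semicontinuous under weak convergence of measures with uniformly bounded supports, provided the limit has invertible total mass.
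\end{lemma}

\begin{proof}
The projection onto such a subspace commutes with $W$ and $W^+$, so $t$ is replaced by its compression. The first claim now follows from Jensen's inequality. For the second, write
\[
 \cE^+(\mu)=\int\tr(W^+d\mu)-\int\bigl(\dim\cH+\log\det W+\log\det f\bigr)\,d\nu ,
\]
normalize the measures, and use the last assertion of Proposition~\ref{pro:P2}.
\end{proof}

Since $W$ can be negative outside $[-2,2]$, identity~\eqref{eq:rel} does not by itself bound $\cE^+$ or $\cL$. The next lemma supplies such a bound.

\begin{lemma}\label{lem:bound}
Suppose that $\|\be^2-I\|_2$, $\|J-J_\be\|_2$, $\|V-I\|_2$, $\|V^{-1}\|$, and $\sup_n\|A_n^{-1}\|$ are at most $r$. Then $\cE^+(\mu)+\cL(\mu)\le C$, where $C$ depends on $r$ but not on $\dim\cH$.
\end{lemma}

\begin{proof}
The three terms on the right of~\eqref{eq:rel} are bounded in terms of $r$. Hence $\cE(\mu)\le C$, and $\cE^+(\mu)$ is finite.

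\textbf{Step 1: $\cL(\mu)\le C$.} Replace $B_0$ by $\widehat B_0:=B_0-\be+(\be-I)^+$, which has bounded Hilbert--Schmidt norm. Join the resulting matrix to its mirror image by an identity block, and call the two-sided matrix $\widehat J$. On symmetric sequences $\widehat J$ acts as $J$ with $B_0$ replaced by $\widehat B_0+I\ge B_0$. So the eigenvalues of $\widehat J$ above $2$ dominate those of $J$.

Apply Proposition~\ref{pro:P2} to the compressions of $\widehat J$ to the indices $n\ge-n_0$. The right-hand sides are bounded uniformly in $n_0$. Letting $n_0\to\infty$ and using the min--max principle, we get $\sum_{y_p>2}F(y_p)\le C$. The eigenvalues below $-2$ are treated in the same way, with antisymmetric sequences and $\widehat B_0:=B_0-\be-(-\be-I)^+$.

\textbf{Step 2: the matrix $Z:=\mu(\bR\setminus[-2,2])$ obeys $\tr Z^3\le C(1+\cE^+(\mu))$.} Put $\epsilon(y):=1-y^2/4$ and
\[
 \Theta(y):=\epsilon(y)\,W^{-1/2}(I-t)^+W^{-1/2},\qquad |y|<2 .
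\]
By~\eqref{eq:W}, $0\le\Theta\le I$ and $\|\Theta\|_2^2\le\|(I-t)^+\|_2^2\le2\tr\Phi(t)$. The description of $\mu_\be$ shows that $Z_0:=I-\int W^{-1}d\nu$ satisfies $\|Z_0\|_2\le r$. With $H:=G-I+Z_0$ we have $\|H\|_2\le C$ and
\[
 Z\le G-\int f\,d\nu=H+\int W^{-1/2}(I-t)W^{-1/2}\,d\nu\le H+\int\Theta\,\frac{d\nu}\epsilon .
\]
For all $a>0$,
\[
 \int_{\epsilon<a^2}\frac{d\nu}\epsilon\le Ca,\qquad \int_{\epsilon\ge a^2}\frac{d\nu}{\epsilon^2}\le\frac Ca .
\]
Let $v$ be a unit eigenvector of $Z$ with eigenvalue $z$, and put $\theta^2:=\int\langle\Theta v,v\rangle^2d\nu$. Splitting the integral at $\epsilon=a^2$, we get
\[
 z\le\langle Hv,v\rangle+Ca+Ca^{-1/2}\theta .
\]
Optimizing in $a$ gives $z^3\le C(|\langle Hv,v\rangle|^3+\theta^2)$. Summation over an eigenbasis yields
\[
 \tr Z^3\le C\|H\|_2^3+C\int\|\Theta\|_2^2\,d\nu\le C\bigl(1+\cE^+(\mu)\bigr).
\]

\textbf{Step 3.} Let $\psi_p$ be orthonormal eigenvectors of $J$ for the eigenvalues $y_p$, and put $v_p:=VP\psi_p$. Then $Z=\sum\langle\,\cdot\,,v_p\rangle v_p$. The Gram matrix of the $v_p$ has the same nonzero eigenvalues as $Z$, so $\sum\|v_p\|^6\le\tr Z^3$. By~\eqref{eq:W}, H\"older's inequality, and the two previous steps,
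\begin{align*}
 \cE^+(\mu)-\cE(\mu)&\le\|\be\|\sum_p(|y_p|-2)\|v_p\|^2\\
 &\le C\cL(\mu)^{2/3}(\tr Z^3)^{1/3}\le C\bigl(1+\cE^+(\mu)\bigr)^{1/3}.
\end{align*}
Since $\cE(\mu)\le C$ and $\cE^+(\mu)$ is finite, $\cE^+(\mu)\le C$.
\end{proof}

\end{document}
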